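# The unit lattices of number fields are dense in every signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a signature $(r_1,r_2)$ of unit rank $r\ge 2$ and degree $n$. We prove that the logarithmic unit lattices of the rings of integers of $S_n$-fields of this signature, taken up to scaling, are dense in $\mathrm{SL}_r(\mathbb R)/\mathrm{SL}_r(\mathbb Z)$. Density was previously known only for totally real fields, and only when non-maximal orders are allowed. For rings of integers it was open even for cubic fields. We deform the polynomials of Cassels and Shapira and determine the full unit groups of the resulting fields without determining their rings of integers.

## 1. Introduction

Throughout, fix integers $r_1,r_2\ge0$ with $s:=r_1+r_2\ge3$, and put $n=r_1+2r_2$ and $r=s-1$. Let $d_j=1$ for $j\le r_1$ and $d_j=2$ for $r_1<j\le s$. Write $d=(d_1,\dots,d_s)$ and $\mathbf 1=(1,\dots,1)$, and let $H=\mathbf 1^\perp\subset\mathbb R^s$.

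Let $K$ be a number field of signature $(r_1,r_2)$ and discriminant $D_K$. Order its infinite places $\sigma_1,\dots,\sigma_s$ with the real ones first, and put $\operatorname{Log}u=(d_j\log|\sigma_ju|)_j$. By Dirichlet's theorem,
$$\Lambda_K=\operatorname{Log}\mathcal O_K^\times$$
is a lattice in $H$. So is the image $\Lambda_K^+$ of the units that are positive at all real places.

For a real vector space $V$ of dimension $r$, let $\mathcal X(V)\cong\mathrm{SL}_r(\mathbb R)/\mathrm{SL}_r(\mathbb Z)$ be the space of lattices in $V$ up to scaling. Let $\mu$ be its $\mathrm{GL}(V)$-invariant probability measure. We call the class $[\Lambda]$ the *shape* of $\Lambda$. The question of which shapes unit lattices can have goes back to Gromov and Margulis (see [DS, C+]).

### 1.1. Previous results

Much is known if $\mathcal O_K$ is replaced by an arbitrary order in a totally real field.

- Shapira [Sh] determined the unit groups of a family of orders in each degree. Their shapes converge to a single point.
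- For cubic orders, Cusick [Cu] found an arc of limit shapes. David and Shapira [DS] found countably many curves and conjectured density. Corso and Rodriguez Hertz [CR] proved unboundedness.
- Dang, Gargava and Li proved density for totally real cubic orders [DGL1], and then for totally real orders of every degree [DGL2].

The last result is the strongest to date. Its proof passes to suborders $\mathbb Z+q\mathcal O$, so it does not apply to maximal orders.

Density for maximal orders is posed as an open problem in [DGL2]. The authors note that even unboundedness, or non-empty interior of the closure, would be interesting. They also ask about other signatures. For totally real cubic fields, density is suggested by the data of Chari et al. [C+] and is recorded as a conjecture in [DGL2]. In that case the hexagonal shape is known to be a limit point [ZJ].

For some small Galois groups the shapes are confined to proper closed subsets [HHV, C+]. See [Cr+] for a recent account of unit rank two.

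### 1.2. New results

**Theorem 1.** *Let $\Omega\subset\mathcal X(H)$ be open and non-empty. There are infinitely many number fields $K$ of signature $(r_1,r_2)$, with Galois closure of group $S_n$, such that $[\Lambda_K]\in\Omega$ for a suitable ordering of the places. Moreover, there is $\delta>0$ such that, for all large $D$, at least $D^\delta$ non-isomorphic such fields have $|D_K|\le D$. The same statements hold for $\Lambda_K^+$.*

This solves the maximal order problem of [DGL2], including the cubic conjecture, and does so in every signature. It also determines, for the group $S_n$, the closure of the set of shapes in the Main Question of [C+].

When $r_2=0$, the lattice $\Lambda_K^+$ is the period lattice of the compact orbit of the positive diagonal group through $\mathcal O_K$ in $\mathrm{SL}_n(\mathbb R)/\mathrm{SL}_n(\mathbb Z)$. So the periodic tori attached to maximal orders already have dense shapes.

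The fields are explicit. For $a\in\mathbb Z_{>0}^s$ put
$$N=\sum_i a_i,\qquad \alpha_i=a_i/d_i,\qquad b_i=d_iN-(n-1)a_i .$$
Note that $\sum_i b_i=N$. Call $a$ *admissible* if:

- **(A1)** the $a_i$ are pairwise distinct, and the $\alpha_i$ are pairwise distinct;
- **(A2)** $b_i>0$ for all $i$;
- **(A3)** $\gcd(N,n-1)=1$.

Define
$$f(T,X)=\prod_{i=1}^s\bigl(X^{d_i}+T^{a_i}\bigr)-X^{n-1}.$$
For a prime $p$, let $\theta$ be a root of $f(p,X)$, and put
$$K_{a,p}=\mathbb Q(\theta),\qquad u_i=1+p^{a_i}\theta^{-d_i},\qquad u^v=\prod_i u_i^{v_i}\quad(v\in\mathbb Z^s).$$
For $x\in\mathbb R_{>0}^s$ define a linear map $B_x:\mathbb R^s\to\mathbb R^s$ by
$$(B_xv)_j=x_jv_j+\sum_{i=1}^s(d_jx_i-d_ix_j)^+\,(v_j-v_i),$$
where $t^+=\max(t,0)$. Finally, put
$$E_a=\{v\in\mathbb Z^s: b\cdot v=0\},\qquad L_a=B_a(E_a).$$
We will see in §2 that $L_a$ is a lattice in $H$.

We say that a statement holds for *almost all primes* if it fails for only $O(Y^{1/2}\log Y)$ primes $p\le Y$.

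**Theorem 2.** *Fix an admissible $a$. For almost all primes $p$, the field $K=K_{a,p}$ has signature $(r_1,r_2)$, is ramified at $p$, and satisfies*
$$\mathcal O_K^\times=\{\pm u^v: v\in E_a\}.$$
*Along these primes, with the places ordered as in Lemma 2.2, we have $[\Lambda_K]\to[L_a]$ and $[\Lambda_K^+]\to[L_a^+]$. Here $L_a^+\subset L_a$ is the sublattice defined in (2.4).*

Let $\Sigma$ be the relatively open polytope
$$\Sigma=\Bigl\{x\in\mathbb R_{>0}^s:\ \sum_i x_i=1,\ (n-1)x_i<d_i\text{ for all }i\Bigr\}.$$
It contains $d/n$.

**Theorem 3.** *Let $N\to\infty$ through primes, and let $a$ range over the admissible vectors with sum $N$. Then the pairs $(a/N,[L_a])$ equidistribute in $\Sigma\times\mathcal X(H)$ with respect to the product of normalized Lebesgue measure and $\mu$. The same holds for $L_a^+$.*

Theorem 3 concerns our family only. We make no claim about equidistribution when all fields are ordered by discriminant.

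*Example.* Take signature $(3,0)$ and $a=(2,3,4)$, so that $b=(5,3,1)$. For almost all $p$, the field defined by $(\theta+p^2)(\theta+p^3)(\theta+p^4)=\theta^2$ has fundamental units $u_1u_3^{-5}$ and $u_2u_3^{-3}$. The limit lattice $L_a$ has basis $(15,5,-20)$, $(5,7,-12)$.

### 1.3. The method and its sources

The starting point is Shapira's analysis [Sh] of the polynomials $\prod(X-m_i)-1$ of Cassels [Ca]. The roots lie very close to the $m_i$, and the factors $\theta-m_i$ are units. After scaling, their logarithm vectors converge to an explicit configuration. One then bounds the index of the group they generate and shows that it is one.

We replace the constant $1$ by $X^{n-1}$ and take the parameters to be powers of one prime $p$. The factors are then units at every prime ideal except one, $\mathfrak p$, and they generate a group of rank $r+1$. The true units are cut out by the single equation $b\cdot v=0$, whose coefficients we are free to vary. This has the same effect as passing to a sublattice of index $N$, which in [DGL1, DGL2] is achieved by shrinking the order.

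Building units from elements of prime-power norm is classical. It appears in work of Shanks [Sk] and Yamamoto [Ya] on quadratic fields, and in the cubic families of Levesque and Rhin (see [Ad]).

A main obstacle for maximal orders has been the need for a squarefree sieve (see [C+]). We avoid it in two steps.

1. The term $X^{n-1}$ forces $p$ to ramify. This bounds the index of our units in $\mathcal O_K^\times$ independently of $p$, by the classical comparison of units with the discriminant due to Remak and Silverman [Si].
2. The finitely many primes that could divide the index are excluded by an integrality argument in $\mathbb Z[[T]]$ and Hilbert's irreducibility theorem.

Besides textbook facts, we use the following two results.

**Hilbert irreducibility** [Se, §§3.3–3.4]. *Let $g\in\mathbb Q[T,T^{-1}][Z]$ be monic in $Z$ and irreducible over $\mathbb Q(T)$. For all but $O(Y^{1/2}\log Y)$ positive integers $t\le Y$, the polynomial $g(t,Z)$ is irreducible over $\mathbb Q$ and has the same Galois group as $g$, as a permutation group.*

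**Equidistribution of Hecke points** [COU, GM]. *Let $M$ be a lattice in $\mathbb R^r$, where $r\ge2$. As $N\to\infty$ through primes, the shapes of the sublattices of index $N$ in $M$ equidistribute in $(\mathcal X(\mathbb R^r),\mu)$.*

## 2. The fields and their visible units

In §§2–3 the admissible vector $a$ is fixed, and $K=K_{a,p}$. Dividing the equation $f(p,\theta)=0$ by $\theta^n$ gives
$$u_1\cdots u_s=\theta^{-1}.\tag{2.1}$$

**Lemma 2.1.** *Let $p$ be an odd prime.*

1. *The polynomial $f(p,X)$ is irreducible over $\mathbb Q$, and its Galois group is 2-transitive. In particular, the only subfields of $K$ are $\mathbb Q$ and $K$.*
2. *The prime $p$ divides $D_K$.*
3. *For $v\in\mathbb Z^s$, the element $u^v$ lies in $\mathcal O_K^\times$ if and only if $v\in E_a$.*

*Proof.* Expand $\prod_i(X^{d_i}+p^{a_i})$. The constant term is $p^N$. For $k\ge1$, the coefficient of $X^k$ is the sum of the terms $p^{N-\sum_{i\in I}a_i}$ over the sets $I$ with $\sum_{i\in I}d_i=k$. By (A2), each of these exponents exceeds $N-kN/(n-1)$. So the $p$-adic Newton polygon of $f(p,X)$ has vertices $(0,N)$, $(n-1,0)$ and $(n,0)$.

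By (A3), $f(p,X)$ is therefore the product over $\mathbb Q_p$ of a linear factor and an irreducible factor of degree $n-1$, and the latter defines a totally ramified extension. Since $f(p,X)\equiv X^{n-1}(X-1)\pmod p$, the root of the linear factor is congruent to $1$ modulo $p$.

If $f(p,X)$ were reducible over $\mathbb Q$, this root would be an integer dividing $p^N$, and so would equal $1$. But $f(p,1)>0$. Hence $f(p,X)$ is irreducible. A decomposition group at $p$ fixes one root and is transitive on the others, so the Galois group is 2-transitive and hence primitive. This proves (1).

We also obtain $p\mathcal O_K=\mathfrak p^{n-1}\mathfrak q$, with $\operatorname{ord}_{\mathfrak p}\theta=N$ and $\operatorname{ord}_{\mathfrak q}\theta=0$. As $n\ge3$, this proves (2).

The algebraic integer $\theta$ divides $p^N$, and each $\theta^{d_i}+p^{a_i}$ divides $\theta^{n-1}$. So $u_i$ is a unit at every prime not above $p$. The element $p^{a_i}\theta^{-d_i}$ has order $a_i>0$ at $\mathfrak q$, and order $-b_i<0$ at $\mathfrak p$. Hence $u_i\mathcal O_K=\mathfrak p^{-b_i}$, which proves (3). ∎

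We need two properties of $B_x$.

First, order the indices so that $x_i/d_i$ is non-decreasing. Then $B_x$ is triangular with positive diagonal entries, so it is invertible.

Second, the identity $t^+-(-t)^+=t$ gives
$$\sum_j(B_xv)_j=\sum_jv_j\Bigl(x_j+\sum_i(d_jx_i-d_ix_j)\Bigr)=\sum_jv_j\Bigl(d_j\sum_ix_i-(n-1)x_j\Bigr).\tag{2.2}$$
For $x=a$ the right side is $b\cdot v$. So $B_a$ maps $b^\perp$ isomorphically onto $H$, and $L_a$ is a lattice in $H$.

For $j\le r_1$ put
$$e_j(v)=v_j+\sum_{i\le r_1,\ a_i>a_j}(v_i-v_j).$$

**Lemma 2.2.** *For large $p$, the field $K$ has signature $(r_1,r_2)$. Its places can be ordered so that, for each fixed $v\in\mathbb Z^s$,*
$$\operatorname{Log}u^v=-(\log p)\,B_av+o(1)\qquad(p\to\infty),\tag{2.3}$$
*and so that, for large $p$, the sign of $\sigma_j(u^v)$ is $(-1)^{e_j(v)}$ for all $j\le r_1$ and all $v$.*

*Proof.* Fix $j$. Put $\kappa_j=\sum_id_i\max(\alpha_i,\alpha_j)$ and $k_j=\sum_{\alpha_i<\alpha_j}d_i$. We have $\kappa_j\ge n\alpha_j>(n-1)\alpha_j$, and the $\alpha_i$ are distinct. Therefore
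$$p^{-\kappa_j}f(p,p^{\alpha_j}Z)\longrightarrow Z^{k_j}(Z^{d_j}+1)$$
coefficientwise.

By Rouché's theorem, for each $\zeta$ with $\zeta^{d_j}=-1$ there is exactly one root of $f(p,X)$ of the form $p^{\alpha_j}(\zeta+o(1))$. If $d_j=1$, this root is real by uniqueness. If $d_j=2$, we obtain a pair of non-real conjugate roots. As $j$ varies we obtain $n$ distinct roots, which gives the signature.

Define $\sigma_j$ by $\sigma_j\theta=p^{\alpha_j}(\zeta_j+o(1))$, where $\zeta_j=-1$ if $d_j=1$ and $\zeta_j=\sqrt{-1}$ if $d_j=2$. For $i\ne j$,
$$\sigma_ju_i=1+p^{d_i(\alpha_i-\alpha_j)}\bigl(\zeta_j^{-d_i}+o(1)\bigr).$$
It follows that
$$d_j\log|\sigma_ju_i|=(d_ja_i-d_ia_j)^+\log p+o(1).$$
It also follows that, for $j\le r_1$ and large $p$, the number $\sigma_ju_i$ is negative exactly when $i\le r_1$ and $a_i>a_j$.

By (2.1),
$$u^v=\theta^{-v_j}\prod_{i\ne j}u_i^{\,v_i-v_j}.$$
We have $d_j\log|\sigma_j\theta|=a_j\log p+o(1)$, and $\sigma_j\theta<0$ for $j\le r_1$. Both assertions follow. ∎

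Define
$$P_a=\{v\in\mathbb Z^s: e_1(v)\equiv\dots\equiv e_{r_1}(v)\ (\mathrm{mod}\ 2)\},\qquad L_a^+=B_a(E_a\cap P_a).\tag{2.4}$$
If $r_1\le1$, then $P_a=\mathbb Z^s$. For large $p$, one of $\pm u^v$ is positive at all real places exactly when $v\in P_a$. The group $P_a$ contains $2\mathbb Z^s$ and $\mathbf 1$. It depends only on the relative order of $a_1,\dots,a_{r_1}$.

## 3. The visible units are all the units

Let $\Lambda'=\{\operatorname{Log}u^v:v\in E_a\}$. By Lemma 2.1(3), $\Lambda'\subset\Lambda_K$.

**Lemma 3.1.** *There is a constant $C=C(a)$ such that $[\Lambda_K:\Lambda']\le C$ for all large $p$. For large $p$, the only roots of unity in $K$ are $\pm1$.*

*Proof.* Let $\varepsilon\ne\pm1$ be a unit of $\mathcal O_K$, and put $h=\max_j\log|\sigma_j\varepsilon|$. By Lemma 2.1, $\varepsilon$ generates $K$, and
$$p\le|D_K|\le|\operatorname{disc}\mathbb Z[\varepsilon]|\le(2e^h)^{n(n-1)}.$$
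So for large $p$ we have $\|\operatorname{Log}\varepsilon\|\ge h\ge n^{-2}\log p$. In particular, $\varepsilon$ is not a root of unity.

By Minkowski's convex body theorem, $\operatorname{covol}\Lambda_K\gg_n(\log p)^r$. Now apply (2.3) to a basis of $E_a$. For large $p$ it shows that $\Lambda'$ is a lattice of covolume $(\operatorname{covol}L_a+o(1))(\log p)^r$. The index is the ratio of these two covolumes. ∎

We now treat $T$ as a variable. The polynomial $f(T,X)$ is monic in $X$ and has an irreducible specialization. So it is irreducible over $\mathbb Q(T)$, and $F=\mathbb Q(T)[X]/(f)$ is a field. Put $U_i=1+T^{a_i}X^{-d_i}\in F$ and $U^w=\prod_iU_i^{w_i}$.

**Lemma 3.2.** *Let $\ell$ be a prime, and let $w\in\{0,\dots,\ell-1\}^s$ be non-zero. Then neither $U^w$ nor $-U^w$ is an $\ell$-th power in $F$.*

*Proof.* We have $f(0,1)=0$ and $\partial_Xf(0,1)=1$. By Hensel's lemma for the $T$-adic topology, $f$ has a root in $1+T\mathbb Z[[T]]$. Sending $X$ to this root embeds $F$ in the fraction field of $\mathbb Z[[T]]$. Under this embedding,
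$$U_i\in 1+T^{a_i}+T^{a_i+1}\mathbb Z[[T]].$$
Among the indices with $w_i\ne0$, let $i$ be the one for which $a_i$ is least. It is unique by (A1). Then
$$U^w=1+w_iT^{a_i}+\text{higher terms}.$$

Suppose that $y^\ell=\pm U^w$ with $y\in F$. The ring $\mathbb Z[[T]]$ is a unique factorization domain, so it is integrally closed. Hence $y\in\mathbb Z[[T]]$. The series $y$ is non-constant and has constant term $\pm1$, so
$$y=\pm(1+cT^k+\cdots)$$
with $k\ge1$ and $c$ a non-zero integer. Comparing constant terms to fix the sign, we get $U^w=1+\ell cT^k+\cdots$. Thus $k=a_i$ and $w_i=\ell c$. This contradicts $0<w_i<\ell$. ∎

**Lemma 3.3.** *Fix $\ell$ and $w$ as in Lemma 3.2, and fix a sign $\eta=\pm1$. For almost all primes $p$, the element $\eta u^w$ is not an $\ell$-th power in $K$.*

*Proof.* Let $R=\mathbb Q[T,T^{-1}]$. Since $f(T,0)=T^N$, the element $X$ is invertible in $R[X]/(f)$. So we may form
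$$\mathcal B=\bigl(R[X]/(f)\bigr)[W]\big/(W^\ell-\eta U^w),$$
which is a free $R$-module of rank $n\ell$.

A binomial of prime degree with no root in a field is irreducible over that field. By Lemma 3.2, $\mathcal B\otimes_R\mathbb Q(T)$ is therefore a field. Choose a primitive element $z$ for it over $\mathbb Q(T)$, and clear denominators so that $z\in\mathcal B$. The characteristic polynomial $g\in R[Z]$ of $z$ is irreducible over $\mathbb Q(T)$ and has degree $n\ell$.

For an odd prime $p$, the polynomial $g(p,Z)$ is the characteristic polynomial of the image of $z$ in
$$\mathcal B/(T-p)=K[W]/(W^\ell-\eta u^w).$$
By Hilbert irreducibility, $g(p,Z)$ is irreducible for almost all $p$. In that case the image of $z$ generates a field of degree $n\ell$, which must be the whole algebra. So $W^\ell-\eta u^w$ has no root in $K$. ∎

*Proof of Theorem 2.* There are finitely many triples $(\ell,w,\eta)$ as in Lemma 3.3 with $\ell\le C(a)$. So for almost all $p$, the conclusions of Lemmas 2.1, 2.2 and 3.1 hold, and the conclusion of Lemma 3.3 holds for all these triples. Fix such a prime $p$.

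Suppose that $\Lambda_K\ne\Lambda'$. Then $\Lambda_K/\Lambda'$ contains an element of prime order $\ell\le C(a)$, represented by some unit $\varepsilon$. The kernel of $\operatorname{Log}$ on $\mathcal O_K^\times$ is $\{\pm1\}$, so $\varepsilon^\ell=\eta u^v$ with $v\in E_a$ and $\eta=\pm1$. Write $v=\ell v'+w$ with $v'\in\mathbb Z^s$ and $w\in\{0,\dots,\ell-1\}^s$.

If $w=0$, then $v'\in E_a$ and $\operatorname{Log}\varepsilon=\operatorname{Log}u^{v'}\in\Lambda'$. This contradicts the choice of $\varepsilon$. If $w\ne0$, then $\eta u^w=(\varepsilon u^{-v'})^\ell$. This contradicts the choice of $p$.

So $\Lambda_K=\Lambda'$, and $\mathcal O_K^\times=\{\pm u^v:v\in E_a\}$. It follows that $\Lambda_K^+=\{\operatorname{Log}u^v:v\in E_a\cap P_a\}$. Applying (2.3) to bases of $E_a$ and of $E_a\cap P_a$ gives the two limits. ∎

## 4. The Galois group

By Lemma 2.1, it suffices to find a transposition in the Galois group. We obtain one from a simple branch point. Put
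$$\rho(y)=\frac{(1+y)^{r_1}(1+y^2)^{r_2}}{y},\qquad c=\min_{y>0}\rho(y)>0 .$$

**Lemma 4.1.** *The polynomial $(1+y)^{r_1}(1+y^2)^{r_2}-cy$ has exactly $n-1$ distinct complex roots.*

*Proof.* Its multiple roots are the points at which $\rho=c$ and $\rho'=0$. We have $y\rho'/\rho=\psi-1$, where
$$\psi(y)=\frac{r_1y}{1+y}+\frac{2r_2y^2}{1+y^2}.$$
On $(0,\infty)$ we have $\psi'>0$, and $\psi$ increases from $0$ to $n$. So $\rho$ has exactly one positive critical point $y_0$. It is non-degenerate, and $\rho(y_0)=c$. Thus $y_0$ is a root of multiplicity exactly two. It remains to show that there is no other multiple root.

If $r_2=0$, then $y_0$ is the only solution of $\psi=1$. If $r_1=0$, the solutions are $\pm y_0$, and $\rho(-y_0)=-c\ne c$.

Now let $r_1,r_2\ge1$. There is no negative multiple root, because $\rho\le0$ on $[-1,0)$ and $\psi>1$ on $(-\infty,-1)$. Every solution of $\psi=1$ is a root of
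$$(n-1)y^3+(2r_2-1)y^2+(r_1-1)y-1 .$$
If there were a non-real multiple root $y_1$, the roots of this cubic would be $y_0$, $y_1$ and $\overline{y_1}$. Then $\rho$ would take the same value at all three roots. We show that this is impossible.

Let $q$ be a prime dividing $n-1$, and extend the $q$-adic absolute value to $\overline{\mathbb Q}$. The reciprocals of the three roots are the roots of
$$z^3-(r_1-1)z^2-(2r_2-1)z-(n-1).$$
They all satisfy $|z|_q\le1$. Their product is $n-1$, so at least one satisfies $|z|_q<1$. If all three did, then $q$ would divide $(r_1-1)+(2r_2-1)=n-2$, which is impossible.

So one root $y$ has $|y|_q>1$, and another root $y'$ has $|y'|_q=1$. Then
$$|\rho(y)|_q=|y|_q^{n-1}>1\ge|\rho(y')|_q ,$$
and hence $\rho(y)\ne\rho(y')$. ∎

**Proposition 4.2.** *There is an open neighbourhood $\Sigma_0$ of $d/n$ in $\Sigma$ with the following property. If $a$ is admissible and $a/N\in\Sigma_0$, then $f(p,X)$ has Galois group $S_n$ for almost all primes $p$.*

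*Proof.* For $m\in\mathbb R_{>0}^s$ put
$$g_m(y)=\prod_i(1+m_iy^{d_i})-y,\qquad \phi(m)=\min_{y>0}\ y^{-1}\prod_i(1+m_iy^{d_i}).$$
The function being minimized tends to infinity as $y\to0$ and as $y\to\infty$, locally uniformly in $m$. So $\phi$ is continuous. If $\phi(m)=1$, then $g_m$ has a positive multiple root.

For $\lambda>0$ and $x\in\Sigma$, put $m(\lambda,x)=(\lambda^{nx_i})_i$. Then $\phi(m(\lambda,d/n))=\lambda c$. Let $m^*=m(1/c,d/n)$. The polynomial $g_{m^*}(cy)$ is the one in Lemma 4.1. By continuity of roots, $g_m$ has at least $n-1$ distinct roots for all $m$ in some open neighbourhood $\mathcal V$ of $m^*$.

Choose $0<\lambda_-<1/c<\lambda_+$ such that $m(\lambda,d/n)\in\mathcal V$ for all $\lambda\in[\lambda_-,\lambda_+]$. By continuity and compactness, $d/n$ has an open neighbourhood $\Sigma_0$ such that every $x\in\Sigma_0$ satisfies
$$m([\lambda_-,\lambda_+],x)\subset\mathcal V,\qquad \phi(m(\lambda_-,x))<1<\phi(m(\lambda_+,x)).$$

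Let $x=a/N\in\Sigma_0$. By the intermediate value theorem, there is $\lambda$ such that $m=m(\lambda,x)$ lies in $\mathcal V$ and $\phi(m)=1$. Put $t_0=\lambda^{n/N}$. Then $m_i=t_0^{a_i}$, and
$$f(t_0,X)=X^ng_m(1/X).$$
So $f(t_0,X)$ has one double root $X_0>0$ and $n-2$ simple roots.

Since $t_0$ and $X_0$ are positive, $\partial_Tf(t_0,X_0)>0$. Near $(t_0,X_0)$ the curve $f=0$ is therefore given by
$$T-t_0=\gamma(X-X_0)^2+\cdots,\qquad\gamma\ne0.$$
The monodromy of the roots around $T=t_0$ is thus a transposition. It belongs to $\operatorname{Gal}(f/\mathbb C(T))$, which is a subgroup of $\operatorname{Gal}(f/\mathbb Q(T))$.

By Hilbert irreducibility, the Galois group of $f(p,X)$ contains a transposition for almost all $p$. This group is 2-transitive by Lemma 2.1. So it contains every transposition and equals $S_n$. ∎

## 5. Equidistribution of the limit lattices

Let $M\subset\mathbb Z^r$ be a sublattice of finite index. For a prime $N$ and a non-zero vector $\xi\in\mathbb F_N^r$, put
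$$M(\xi)=\{w\in M:\xi\cdot w\equiv0\ (\mathrm{mod}\ N)\}.$$
The next lemma belongs to a known circle of ideas; compare [EMSS]. For prime moduli it has a short proof.

**Lemma 5.1.** *As $N\to\infty$ through primes, the pairs $(\xi/N,[M(\xi)])$, for $\xi\in\mathbb F_N^r\setminus\{0\}$, equidistribute in $(\mathbb R/\mathbb Z)^r\times\mathcal X(\mathbb R^r)$ with respect to the product of Lebesgue measure and $\mu$.*

*Proof.* Assume that $N\nmid[\mathbb Z^r:M]$, so that $M/NM=\mathbb F_N^r$. Then $\xi\mapsto M(\xi)$ induces a bijection from the lines of $\mathbb F_N^r$ to the sublattices of index $N$ in $M$.

By the Stone–Weierstrass theorem, it suffices to test the functions $e^{2\pi i k\cdot x}\chi([L])$, where $k\in\mathbb Z^r$ and $\chi$ is continuous with compact support.

For $k=0$ the assertion is the equidistribution of Hecke points.

Let $k\ne0$ and $N>\|k\|_\infty$. The factor $\chi([M(\xi)])$ is constant on the non-zero points of each line. The average of $e^{2\pi i k\cdot\xi/N}$ over these points is $-1/(N-1)$, unless the line is orthogonal to $k$ modulo $N$. The orthogonal lines form a proportion at most $1/N$ of all lines. So the total average is $O(\|\chi\|_\infty/N)$, which tends to $0$ as required. ∎

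*Proof of Theorem 3.* Define $\pi:\mathbb R^s\to\mathbb R^r$ by
$$\pi(v)=(v_1-v_s,\dots,v_r-v_s).$$
Its kernel is $\mathbb R\mathbf 1$.

For $x\in\Sigma$ put $\beta(x)=d-(n-1)x$. Since $\beta(x)\cdot\mathbf 1=1$, the map $\pi$ restricts to an isomorphism $\pi_x:\beta(x)^\perp\to\mathbb R^r$. By (2.2), $B_x$ maps $\beta(x)^\perp$ isomorphically onto $H$. So
$$\Phi_x=B_x\circ\pi_x^{-1}:\mathbb R^r\to H$$
is a linear isomorphism that depends continuously on $x\in\Sigma$.

Remove from $\Sigma$ the hyperplanes $x_i=x_j$ and $d_jx_i=d_ix_j$, for $i\ne j$. What remains is a finite union of relatively open convex polytopes, which we call chambers. Their union has full measure in $\Sigma$. For a prime $N>n$, an integer vector $a$ with sum $N$ is admissible exactly when $a/N$ lies in a chamber.

Fix a chamber $\Sigma'$. To treat $L_a$, put $P=\mathbb Z^s$. To treat $L_a^+$, put $P=P_a$, which is the same group for all $a$ with $a/N\in\Sigma'$. In both cases $\mathbf 1\in P$, and $M=\pi(P)$ has finite index in $\mathbb Z^r$.

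Let $a/N\in\Sigma'$, and put $\xi=(a_1,\dots,a_r)\bmod N$. We claim that
$$\pi(E_a\cap P)=M(\xi).$$
The preimages in $P$ of a vector $w\in M$ are the vectors $(w,0)+k\mathbf 1$ with $k\in\mathbb Z$. Since $b\cdot\mathbf 1=N$, one of them lies in $E_a$ exactly when $N$ divides $\sum_{i\le r}b_iw_i$. Since $b_i\equiv-(n-1)a_i\pmod N$, this holds exactly when $\xi\cdot w\equiv0\pmod N$. This proves the claim.

We have $b=N\beta(a/N)$ and $B_a=NB_{a/N}$. Therefore
$$[B_a(E_a\cap P)]=[\Phi_{a/N}M(\xi)].\tag{5.1}$$

Using the first $r$ coordinates, identify $\Sigma'$ with an open polytope in $(0,1)^r\subset(\mathbb R/\mathbb Z)^r$. Then $a\mapsto\xi$ is a bijection from the integer vectors $a$ with $a/N\in\Sigma'$ to the vectors $\xi$ with $\xi/N\in\Sigma'$.

Let $\Psi$ be a bounded continuous function on $\Sigma\times\mathcal X(H)$. Consider the function on $(\mathbb R/\mathbb Z)^r\times\mathcal X(\mathbb R^r)$ that equals $\Psi(x,[\Phi_xL])$ for $x\in\Sigma'$ and vanishes elsewhere. It is bounded, and it is continuous outside the null set $\partial\Sigma'\times\mathcal X(\mathbb R^r)$. Each $\Phi_x$ carries $\mu$ to $\mu$. So Lemma 5.1 and (5.1) give
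$$\frac1{N^r-1}\sum_{a/N\in\Sigma'}\Psi\bigl(a/N,[B_a(E_a\cap P)]\bigr)\longrightarrow\int_{\Sigma'}\int_{\mathcal X(H)}\Psi(x,\cdot)\,d\mu\,dx .$$
Sum over the chambers, and divide by the same relation for $\Psi=1$. ∎

## 6. Proof of Theorem 1

Let $\Sigma_0$ be as in Proposition 4.2. The open set $\Sigma_0\times\Omega$ has positive measure. By Theorem 3, there is an admissible $a$ with $a/N\in\Sigma_0$ and $[L_a]\in\Omega$. Fix this $a$.

By Theorem 2 and Proposition 4.2, for almost all primes $p$ the field $K=K_{a,p}$ has signature $(r_1,r_2)$ and Galois group $S_n$, and satisfies $p\mid D_K$ and $[\Lambda_K]\in\Omega$.

It remains to count these fields. The discriminant of $f(T,X)$ with respect to $X$ is a polynomial in $T$. So there is $A=A(a)>0$ such that
$$|D_K|\le|\operatorname{disc}f(p,X)|\le p^{A}$$
for all these primes. For large $D$, there are $\gg D^{1/A}/\log D$ of them below $D^{1/A}$. Since $p\mid D_K$, a given field with $|D_K|\le D$ arises from at most $\log_2D$ primes. We therefore obtain $\gg D^{1/A}/(\log D)^2$ non-isomorphic fields, and any $\delta\in(0,1/A)$ will do.

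The proof for $\Lambda_K^+$ is the same, with $L_a^+$ in place of $L_a$. ∎

## References

[Ad] B. Adam, Voronoï-algorithm expansion of two families with period length going to infinity, *Math. Comp.* 64 (1995), 1687–1704.

[Ca] J. W. S. Cassels, The product of $n$ inhomogeneous linear forms in $n$ variables, *J. London Math. Soc.* 27 (1952), 485–492.

[C+] S. Chari, S. R. Zapata Ceballos, E. Holmes, F. Jalalvand, R. Y. Njah Nchiwo, K. O'Connor, F. Ramirez, S. Vemulapalli, Unit lattices of $D_4$-quartic number fields with signature $(2,1)$, arXiv:2507.06130.

[COU] L. Clozel, H. Oh, E. Ullmo, Hecke operators and equidistribution of Hecke points, *Invent. Math.* 144 (2001), 327–351.

[CR] E. Corso, F. Rodriguez Hertz, Unboundedness of shapes of unit lattices in totally real cubic fields, arXiv:2502.16338.

[Cr+] J. Cruz, E. Holmes, F. Jalalvand, E. Nunez Lon-Wo, R. Scheidler, H. T. N. Tran, On the geometry and shapes of rank 2 log unit lattices, arXiv:2608.24736.

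[Cu] T. W. Cusick, The regulator spectrum for totally real cubic fields, *Monatsh. Math.* 112 (1991), 217–220.

[DGL1] N.-T. Dang, N. Gargava, J. Li, Density of shapes of periodic tori in the cubic case, arXiv:2502.12754.

[DGL2] N.-T. Dang, N. Gargava, J. Li, Density of shapes of periodic tori in arbitrary rank, arXiv:2611.39831.

[DS] O. David, U. Shapira, Dirichlet shapes of unit lattices and escape of mass, *Int. Math. Res. Not.* 2018, no. 9, 2810–2843.

[EMSS] M. Einsiedler, S. Mozes, N. Shah, U. Shapira, Equidistribution of primitive rational points on expanding horospheres, *Compos. Math.* 152 (2016), 667–692.

[GM] D. Goldstein, A. Mayer, On the equidistribution of Hecke points, *Forum Math.* 15 (2003), 165–189.

[HHV] R. Harron, E. Holmes, S. Vemulapalli, Shapes of unit lattices in $D_p$-number fields, arXiv:2501.12504.

[Se] J.-P. Serre, *Topics in Galois Theory*, Jones and Bartlett, 1992.

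[Sh] U. Shapira, Full escape of mass for the diagonal group, arXiv:1511.07251.

[Si] J. H. Silverman, An inequality relating the regulator and the discriminant of a number field, *J. Number Theory* 19 (1984), 437–442.

[Sk] D. Shanks, On Gauss's class number problems, *Math. Comp.* 23 (1969), 151–163.

[Ya] Y. Yamamoto, Real quadratic number fields with large fundamental units, *Osaka J. Math.* 8 (1971), 261–270.

[ZJ] S. R. Zapata Ceballos, F. Jalalvand, On the squarefree values of degree-$2q$ polynomials, arXiv:2608.10335.
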